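\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}[theorem]
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\vr{\mathbf}
\def\X{\mathcal{X}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\LL{\mathcal{L}}
\def\pp{\mathfrak{p}}
\def\Ind{\mathrm{Ind}}

\title{Universal communication over modulo additive channels:\\ zero error in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At what rate can one communicate, with an efficient decoder, if all that is known about the noise is that it can be compressed? For the modulo additive channel with an individual noise sequence of finite state compressibility $\rho$, Lomnitz and Feder attained the rate $1-\rho$ using feedback, common randomness and exhaustive search. Here the noise may depend on the transmitted codeword, and neither feedback nor common randomness is used. The capacity is then $1-2\rho$. Over every alphabet of prime size, it is shown to be attained by linear codes whose deterministic polynomial time decoder corrects every such noise sequence. The codes are drawn once, in public, and the drawing fails with exponentially small probability. The main tool is a soft decision decoder that handles noise whose description length is up to half the redundancy of the code. It also yields polynomial time binary codes of rate approaching $1-2h_2(\delta)$, in which all but an exponentially small fraction of the messages survive every pattern of $\delta n$ deletions.
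\end{abstract}

\section{Introduction}
Consider the channel $\vr y=\vr x+\vr z$ over an alphabet $\X$, where the noise $\vr z$ is an individual sequence that has no statistical model. Rates are normalized so that the noiseless channel has capacity $1$. Shayevitz and Feder \cite{SF} used feedback to attain one minus the empirical entropy of $\vr z$. Lomnitz and Feder \cite{LF} replaced the empirical entropy by the finite state compressibility $\rho$ of Ziv and Lempel \cite{LZ}, and Misra and Weissman \cite{MW} showed that finite state schemes cannot exceed the resulting rate $1-\rho$.

These works seek a counterpart, for communication, of the Lempel--Ziv algorithm. That algorithm is efficient, needs no auxiliary resources, and is correct on every input. The scheme of \cite{LF} searches an unstructured codebook, needs feedback and common randomness, and is analyzed for noise that does not depend on the transmitted signal. A closer counterpart would be a single efficient code that corrects \emph{all} noise sequences of compressibility at most $\rho$. If efficiency is ignored, the counting arguments of Gilbert and Singleton show that the best rate of such a code is $1-2\rho$. The problem is to decode it.

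Earlier results either restrict the noise or give up efficiency. Guruswami and Smith \cite{GS16} attain capacity efficiently for noise of bounded Hamming weight that is independent of the codeword. Bauwens and Zimand \cite{BZ} allow an arbitrary set of noise sequences, with common randomness and an inefficient decoder. Yasunaga \cite{Yas} shows that, under cryptographic assumptions, low entropy alone does not permit efficient decoding. For a fraction $\delta$ of adversarial bit flips, which is a very special kind of compressible noise, the benchmark for polynomial time list decoding is the Blokh--Zyablov bound \cite{GR,Silas}. Its redundancy is of order $\delta\log^2(1/\delta)$, which is not within a constant factor of the noise entropy. Subfield subcodes of algebraic geometry codes do better as $\delta\to0$ \cite{KT}, but are specific to the Hamming metric. The recent capacity achieving decoders for Reed--Solomon and algebraic geometry codes \cite{BCPZZ,Jer,XYZ} concern Hamming errors over large alphabets, or input lists of bounded size.

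The contributions of this paper are the following. First, the rate $1-2\rho$ is attained with zero error by linear codes with a polynomial time decoder (Theorem~\ref{th:main}). The decoder need not know which finite state machine compresses the noise. If it is given a list of candidate machines, they may have polynomially many states. Second, this is deduced from a general soft decision list decoder (Theorem~\ref{th:list}), which allows polynomially many candidates for each block of logarithmic length. Third, the same decoder is applied to channels that are not additive, including deletion channels (Theorem~\ref{th:general}).

Section~\ref{sec:mot} explains why the usual constructions fail, and Section~\ref{sec:over} outlines the proof. Section~\ref{sec:def} contains the definitions. The modulo additive channel is treated in Section~\ref{sec:main} and other channels in Section~\ref{sec:gen}. Section~\ref{sec:disc} discusses the limitations. The list decoder is constructed in the appendix.

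\section{Motivation}\label{sec:mot}
Three kinds of binary noise have compressibility close to $\rho$: an arbitrary burst of length $\rho n$, evenly spread bit flips of entropy $\rho$ per symbol, and bit flips of entropy $2\rho$ confined to half of the time. An adversary may choose any of these, or any mixture of them.

Evenly spread noise is normally handled by a short inner code. At rate $1-2\rho$, however, the bursts already require all of the redundancy to act globally, since parity checks that lie wholly outside a burst do not help to correct it. No redundancy is left for an inner code. A random interleaver would even out the noise, but only if it were hidden from the adversary.

The outer code must therefore use the soft information directly. Each block of $b$ symbols has about $|\X|^{\rho b}$ plausible values, a fixed power of the size of the outer alphabet, and the decoder must pay only for the \emph{logarithm} of this number. The classical soft decision decoders \cite{GS99,KV} require the number of plausible values to be smaller than the reciprocal of the rate.

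\section{Overview of the main results}\label{sec:over}
The code consists of $s=\Theta(\log n)$ interleaved rows. Each row lists the residues of a function on a Garcia--Stichtenoth curve over a fixed field of size $q$. Each column is multiplied by a random invertible matrix, in the spirit of Thommesen \cite{Tho}, and forms one block of the transmission.

The starting point is interpolation with hidden derivatives, introduced by Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}. One seeks a polynomial relation among the unknown functions and their first $m$ derivatives, although no derivative is transmitted. Here the order of vanishing assigned to a candidate block decreases linearly with its description length. A count of monomials shows that the derivative of order $j$ lets each redundant symbol pay for $1/(j+1)$ nats of noise, which gives $\ln m$ nats in total. The genus of the curve permits $m$ to be almost $\sqrt q$, while a redundant symbol costs $\ln q$ nats. The ratio is one half, which is exactly what the rate $1-2\rho$ requires.

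Interpolation yields one relation among $s$ functions, and this is far from determining them. The same obstacle is familiar for interleaved codes, where it is avoided by assuming random errors \cite{CS} or by sacrificing rate \cite{PV}. Moreover, in small characteristic a differential equation says little even about a single function. Both difficulties are overcome in two steps.

The first step uses symmetry. The interpolation constraints assign a \emph{degree} to every space of polynomials, and a space of large degree consists of valid relations. The degree, averaged over the column matrices, is invariant under adding multiples of some rows to the other rows. The canonical space of large average degree, a term of the Harder--Narasimhan filtration (compare \cite{FW}), inherits this invariance. As a result, one relation forces every small group of rows of all candidate messages into a subspace of low dimension.

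The second step passes from the average degree to the actual one. A stability argument, of the kind used by Bousquet and Elisseeff \cite{BE} in learning theory, shows that the two are close. The failure probability must also be small enough for a union bound over all received words. This is achieved by carrying out the analysis on tuples of candidate messages. Finally, a random subcode reduces the remaining subspace to a short list, as in \cite{GX}.

\section{Channel model and definitions}\label{sec:def}
\subsection{Notation}
The alphabet $\X$ is the field of $p$ elements, where $p$ is a fixed prime. Logarithms denoted $\log$ are to base $p$, and the rate of a code $\mathcal C\subseteq\X^n$ is $\frac1n\log|\mathcal C|$. The binary entropy function is $h_2$, $\Ind(\cdot)$ is an indicator, and $x_+=\max(x,0)$. Asymptotic notation refers to $n\to\infty$ with all other parameters fixed. In particular, the exponent of a polynomial running time may depend on the gap to capacity.

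\subsection{Channel model}
A finite state encoder $F$ reads a sequence letter by letter. At each step it changes its state and emits a binary string, possibly empty. It is \emph{information lossless} if, from every initial state, the output and the final state determine the input \cite{LZ}. Its compression ratio on $\vr z\in\X^n$ is $\rho_F(\vr z)=|F(\vr z)|/(n\log_2p)$. For a family $\mathcal F$ of information lossless encoders let
\[
\mathcal Z_n(\rho,\mathcal F)=\{\vr z\in\X^n:\ \rho_F(\vr z)\le\rho\text{ for some }F\in\mathcal F\}.
\]
Let $\mathcal F(S)$ be the family of all such encoders with at most $S$ states. If an infinite sequence has finite state compressibility smaller than $\rho$, then for some $S$ all its sufficiently long prefixes lie in $\mathcal Z_n(\rho,\mathcal F(S))$.

The channel is $\vr y=\vr x+\vr z$. The noise is chosen from $\mathcal Z_n(\rho,\mathcal F)$ with full knowledge of the system, the message, and any random choices that the system makes.

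\begin{definition}
The capacity $C_0(\rho)$ is the supremum of the rates at which, for every $S$ and all large $n$, some code corrects every $\vr z\in\mathcal Z_n(\rho,\mathcal F(S))$.
\end{definition}

\begin{definition}
A \emph{metric} with $N$ blocks of length $b$ is a list $P=(P_1,\ldots,P_N)$ of probability distributions on $\X^b$, given as tables of rational numbers. A word whose first $N$ blocks are $\vr x_1,\ldots,\vr x_N$ has \emph{description length}
\[
L_P(\vr x)=-\sum_{a=1}^N\log P_a(\vr x_a).
\]
\end{definition}
At most $p^{t}$ words in $\X^{Nb}$ have description length at most $t$.

\section{Universal communication over the modulo additive channel}\label{sec:main}
\subsection{A bound on the capacity}
The following is Singleton's argument, adapted to the present model.

\begin{theorem}\label{th:conv}
Let $0<\rho\le\frac12$ and $0<\epsilon<2\rho$. There is an $S$ such that every system of rate at least $1-2\rho+\epsilon$ has average error probability at least $\frac12-o(1)$ against noise from $\mathcal Z_n(\rho,\mathcal F(S))$. This holds even with feedback and with common randomness known to the adversary.
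\end{theorem}
\begin{proof}
Let $v=\lfloor(\rho-\epsilon/4)n\rfloor$ and $k=\lceil16/\epsilon\rceil$. Consider the machine that emits one flag bit per $k$ letters, followed by the letters themselves if they are not all zero. On a sequence that vanishes outside an interval of length $v$ it emits at most $n/k+(v/k+2)(k\log_2p+1)$ bits. For large $n$ its compression ratio is therefore at most $\rho$.

Fix all random choices of the system, and group the messages by the first $n-2v$ symbols sent in the absence of noise. Pair the messages within each group. At most $p^{n-2v}$ messages, a vanishing fraction, remain unpaired. For each pair, let the output follow the common prefix, then the encoder of the first message for $v$ symbols, and then the encoder of the second. For either message this requires noise on one interval of length $v$ only. The decoder sees the same output in both cases and errs in at least one of them.
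\end{proof}

\subsection{Attaining the capacity in polynomial time}
\begin{theorem}\label{th:main}
Fix $0<\rho<\frac12$, $0<\epsilon<1-2\rho$ and $\alpha\ge1$. Let $\mathcal F$ be either
\begin{enumerate}[(i)]
\item the family of all information lossless encoders with at most $\ln n/\ln\ln n$ states, or
\item a given list of at most $n^\alpha$ information lossless encoders, each with at most $n^\alpha$ states.
\end{enumerate}
A randomized algorithm constructs, in expected polynomial time, a linear code $\mathcal C\subseteq\X^n$ of rate at least $1-2\rho-\epsilon$ and a deterministic polynomial time decoder. With probability $1-2^{-\Omega(n)}$ over the construction, the decoder recovers $\vr x$ from $\vr x+\vr z$ for \emph{every} $\vr x\in\mathcal C$ and \emph{every} $\vr z\in\mathcal Z_n(\rho,\mathcal F)$. The code does not depend on $\mathcal F$.
\end{theorem}

Together with Theorem~\ref{th:conv}, this gives:
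\begin{corollary}
$C_0(\rho)=1-2\rho$ for $0<\rho<\frac12$, and every smaller rate is attained in polynomial time.
\end{corollary}

A fixed block-to-variable code compresses all binary words of weight at most $\delta n$ to a ratio arbitrarily close to $h_2(\delta)$. Hence:
\begin{corollary}
For $\delta<\frac12$, binary linear codes of any rate below $1-2h_2(\delta)$ correct $\delta n$ errors in polynomial time.
\end{corollary}
For $\delta=0.01$ this rate is $0.838$, while the Blokh--Zyablov bound for list decoding is $0.778$.

Theorem~\ref{th:main} rests on the following result, which is proven in the appendix.

\begin{theorem}\label{th:list}
Fix $0<R<1$, $\epsilon>0$ and $C\ge1$. For every large $n$ there are integers $N,b$ with $C\log n\le b=O(\log n)$ and $n-o(n)\le Nb\le n$, for which the following holds. A randomized algorithm constructs, in expected polynomial time, a linear code $\mathcal C_0\subseteq(\X^b)^N$ and a deterministic polynomial time list decoder, such that:
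\begin{enumerate}[(a)]
\item $|\mathcal C_0|\ge p^{Rn}$.
\item For every set $\mathcal A$ of blocks, at most $p^{\,b|\mathcal A|-(1-R-\epsilon)n}$ nonzero codewords vanish outside $\mathcal A$.
\item For every fixed metric $P$, with probability at least $1-p^{-3n}$ over the construction, the decoder given $P$ returns a list of size $O(1)$ that contains every $\vr x\in\mathcal C_0$ with
\[
L_P(\vr x)\le\Big(\frac{1-R}2-\epsilon\Big)n .
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let us first turn $\mathcal F$ into a metric. Put $\beta=\lceil b\log_2p\rceil$. For an encoder $F$ with $S$ states and $\omega\in\X^b$, let $l_F(\omega)$ be the shortest output length on $\omega$ over all initial states, truncated at $\beta$. If $F$ is information lossless, at most $S^22^j$ words have $l_F(\omega)=j<\beta$. Therefore $\sum_\omega2^{-l_F(\omega)}\le S^2\beta+1$. Let $P_F$ be the distribution proportional to $2^{-l_F}$.

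In case (ii), let $P^*$ be the average of $P_F$ over the list. In case (i), note that $P_F$ depends only on the table of transitions and of output lengths truncated at $\beta$. There are at most $n^{3p}$ such tables for large $n$, and $P^*$ is the average over all of them, lossless or not. In both cases $P^*$ is computable in polynomial time. Using it in every block gives
\begin{equation}\label{eq:cost}
L_{P^*}(\vr z)\le\rho n+\alpha'N\log n\qquad\text{for all }\vr z\in\mathcal Z_n(\rho,\mathcal F),
\end{equation}
where $\alpha'=3p+3\alpha+1$.

Apply Theorem~\ref{th:list} with $R=1-2\rho-\epsilon$, with $\epsilon/8$ in place of $\epsilon$, and with $C=8\alpha'/\epsilon$. The right side of \eqref{eq:cost} is then at most $\rho'n$, where $\rho'=\rho+\epsilon/8$. This is within the radius in (c). Draw independent uniform invertible linear maps $\pi_1,\ldots,\pi_N$ of $\X^b$. The code $\mathcal C$ is obtained from $\mathcal C_0$ by applying $\pi_a$ to block $a$ and padding with zeros to length $n$.

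Given $\vr y$, the decoder runs the list decoder with the metric $P_a(\omega)=P^*(\vr y_a-\pi_a\omega)$, and selects a listed word of least description length. For fixed $\pi_a$ there are at most $p^n$ such metrics. Hence (c) holds for all $\vr y$ at once, except with probability $p^{-2n}$.

In that case an error can occur only if a nonzero codeword is the difference of two words in $\X^{Nb}$ with $L_{P^*}\le\rho'n$. There are at most $p^{2\rho'n}$ such differences. Fix a nonzero one, and let $\mathcal A$ be its set of nonzero blocks. Its preimage under the $\pi_a$ is uniform over the $(p^b-1)^{|\mathcal A|}$ words with that support. By (b), it lies in $\mathcal C_0$ with probability at most
\begin{equation}\label{eq:collide}
\frac{p^{\,b|\mathcal A|-(2\rho+7\epsilon/8)n}}{(p^b-1)^{|\mathcal A|}}\le2^Np^{-(2\rho+7\epsilon/8)n}.
\end{equation}
The union bound over all differences is $2^Np^{-5\epsilon n/8}=2^{-\Omega(n)}$.
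\end{proof}

\section{Channels that are not additive}\label{sec:gen}
A block of length $C\log n$ can afford to describe its own position in the received word. This allows the same decoder to handle loss of synchronization.

\begin{theorem}\label{th:general}
Let $0<\rho<\frac12$, and suppose that each input $\vr x\in\X^n$ has a set $\Gamma(\vr x)$ of at most $p^{\rho n}$ possible outputs. Suppose there is a constant $\alpha'\geq 1$ such that, for all $b=O(\log n)$ and $N\le n/b$, a metric $P^{\vr y}$ can be computed from $\vr y$ in polynomial time and satisfies
\[
L_{P^{\vr y}}(\vr x)\le\rho n+\alpha'N\log n\qquad\text{whenever }\vr y\in\Gamma(\vr x).
\]
Then for $0<\epsilon<1-2\rho$ a randomized algorithm constructs, in expected polynomial time, a deterministic polynomial time encoder and decoder of rate at least $1-2\rho-\epsilon$. With probability $1-2^{-\Omega(n)}$, all but a fraction $2^{-\Omega(n)}$ of the messages are decoded correctly from every one of their possible outputs.
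\end{theorem}
\begin{proof}
Repeat the previous construction, with the $\pi_a$ now uniform among all permutations of $\X^b$ and with the metric $P^{\vr y}_a(\pi_a\omega)$. There are at most $p^{2n}$ outputs, so (c) holds for all of them except with probability $p^{-n}$.

Fix $\mathcal C_0$ and a message, and condition on its codeword $\vr x$. An error requires another codeword $\vr x'$ with $L_{P^{\vr y}}(\vr x')\le\rho'n$ for some $\vr y\in\Gamma(\vr x)$. There are at most $p^{2\rho'n}$ such words. If $\vr x'$ differs from $\vr x$ exactly on the blocks in $\mathcal A$, its preimage is uniform over the words that differ from the preimage of $\vr x$ exactly on $\mathcal A$. Thus \eqref{eq:collide} applies again. The expected fraction of messages for which an error is possible is $2^{-\Omega(n)}$, and Markov's inequality completes the proof.
\end{proof}

\begin{corollary}
For the binary channel that deletes at most $\delta n$ bits, where $0<\delta<\frac12$ and $h_2(\delta)<\frac12$, the conclusion of Theorem~\ref{th:general} holds with rate $1-2h_2(\delta)-\epsilon$.
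\end{corollary}
\begin{proof}
Each input has at most $2^{nh_2(\delta)}$ outputs. Let $P^{\vr y}_a$ choose a uniform substring of $\vr y$ of length at most $b$, and then a uniform supersequence of it of length $b$. A string of length $b-j$ has $\sum_{i\le j}\binom bi\le2^{b\bar h(j/b)}$ such supersequences, where $\bar h(x)=h_2(\min(x,\frac12))$. If block $a$ loses $j_a$ bits, concavity of $\bar h$ gives
\[
L_{P^{\vr y}}(\vr x)\le\sum_ab\,\bar h(j_a/b)+2N\log(n+1)\le nh_2(\delta)+3N\log n.\qedhere
\]
\end{proof}

The rate $1-2h_2(\delta)$ is the one given by Levenshtein's greedy argument \cite{Lev}. The efficient codes of \cite{CJLW,Hae} protect all messages, but have redundancy $O(\delta\log^2(1/\delta))$. For a fixed number of edits, the leading term of the greedy bound was recently matched by explicit codes \cite{Bui}.

\section{Discussion and extensions}\label{sec:disc}
Two unrelated factors of two meet in Theorem~\ref{th:main}. In the converse, the factor arises because the adversary may move halfway between two codewords. In the decoder, it arises because large curves over a field of size $q$ have at most about $\sqrt q$ rational points per unit of genus. For list decoding the first factor disappears and the second does not. Theorem~\ref{th:list} therefore does not attain the list decoding capacity $1-\rho$, and doing so in polynomial time is left open.

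The results have three further limitations. The construction is randomized, and no efficient test of its success is given. The exponent of the running time grows rapidly as $\epsilon\to0$, so the scheme is not practical. Finally, the zero error guarantee uses linearity over a field. It has not been shown for addition modulo a composite number, or for deletions.

\section{Conclusion}
When the noise of a modulo additive channel is constrained only by its finite state compressibility $\rho$, and may otherwise depend on the transmission, the capacity is $1-2\rho$. Over alphabets of prime size, linear codes approach this capacity with zero error and in polynomial time, without feedback or common randomness.

\appendix
The appendix proves Theorem~\ref{th:list}. Standard facts on function fields are taken from \cite{Sti}. Throughout, $n$ is assumed to be large.

\subsection{The code}
It may be assumed that $\epsilon<(1-R)/2$. Put $\eta=\epsilon/10$, $\ell=p^k$, $q=\ell^2$ and $m=p^{k-\lceil\sqrt k\rceil}$, where the constant $k$ is so large that
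\begin{equation}\label{eq:par}
64m/\ell\le\eta,\qquad \ln m\ge(\tfrac12-\eta)\ln q,\qquad\eta m\ge1 .
\end{equation}
Let $\F$ be the field of size $q$. Two more constants, $J$ and $u$, are fixed in \eqref{eq:const}. They depend only on $q$ and $\eta$.

For every power $d>1$ of $\ell$, the tower of Garcia and Stichtenoth \cite{GaS} contains a function field $K/\F$, separable of degree $d$ over a rational field $\F(\xi)$, with the following properties. Its genus is $g\le\ell d$. The pole of $\xi$ is totally ramified, and the place above it is denoted $\infty$. There are $\ell^2-\ell$ finite rational places of $\F(\xi)$ that split completely. The $N=(\ell^2-\ell)d$ places above them are labeled $a=1,\ldots,N$, and $T_a=\xi-\xi(a)$ is a local parameter at $a$. Riemann--Roch spaces $\LL(\cdot)$ and local expansions in $K$ can be computed in polynomial time \cite{Hess}.

Take the largest $d$ with $N\le n/(2C\log n)$. Let $s$ be the largest multiple of $u$ for which $b=2ks$ satisfies $Nb\le n$. Then $N$ and $b$ are as stated in the theorem, $s=\Theta(\log n)$, and $sN\ln q=(1-o(1))\,n\ln p$. Identify $\F^s$ linearly with $\X^b$. Put
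\[
r=\lfloor(1-R-4\eta)N\rfloor,\qquad\LL_0=\LL\Big(\sum_aa-r\infty\Big),\qquad k_0=JNs/u\le\eta sN .
\]
A function $f\in\LL_0$ has at most simple poles, all at the places $a$, and vanishes to order at least $r$ at $\infty$. It is determined by its residues $c_a(f)=(T_af)(a)$. For $\vr f\in\LL_0^s$ the residue $c_a(\vr f)$ is a column in $\F^s$.

Draw independent uniform matrices $A_a\in GL_s(\F)$ and, independently, a uniform $\F$-linear map $\Phi:\LL_0^s\to\F^{2k_0}$. The code is
\[
\mathcal C_0=\big\{(A_ac_a(\vr f))_{a\le N}:\ \vr f\in\LL_0^s,\ \Phi(\vr f)=0\big\}.
\]
Since $g\le\eta N$, the Riemann--Roch theorem gives $\dim\LL_0\ge(R+3\eta)N$. So $\mathcal C_0$ has $\F$-dimension at least $(R+\eta)sN$, which proves (a). The rows of a codeword that vanishes outside $\mathcal A$ lie in $\LL(\sum_{a\in\mathcal A}a-r\infty)$. This space has dimension at most $(|\mathcal A|-r+1)_+$, which proves (b).

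Let $\partial_j$ be the Hasse derivative of order $j$ with respect to $\xi$. The \emph{jet} of $f$ is
\[
[f]=\sum_{j<m}(\partial_jf)\,\theta^j\in K[\theta]/(\theta^m),
\]
and $f\mapsto[f]$ is a ring homomorphism. Let $E=\sum E_\pp\,\pp$ be four times the different of $K/\F(\xi)$. Its support contains $\infty$ and none of the places $a$, and
\begin{equation}\label{eq:degE}
\deg E=4(2g-2+2d)\le16\ell d\le32N/\ell .
\end{equation}

\begin{lemma}\label{lem:pole}
At a place $\pp$ in the support of $E$, $v_\pp(\partial_jf)\ge v_\pp(f)-jE_\pp$. At every other place, $\partial_j$ preserves regularity.
\end{lemma}
\begin{proof}
Let $t$ be a local parameter at $\pp$ and $e=(-v_\pp(\xi))_+$. The coefficients of the Taylor series $f(t+t\sigma)$ in $\sigma$ have valuation at least $v_\pp(f)$. Put $\theta=\xi(t+t\sigma)-\xi(t)$. Then $t^e\theta=\sum_{i\ge1}\beta_i\sigma^i$ with regular $\beta_i$, and $v_\pp(\beta_1)=e+1+v_\pp(d\xi)$. Now $t^e\theta/\beta_1^2$ is a series in $\sigma/\beta_1$ with regular coefficients and linear coefficient $1$, and so its inverse series has regular coefficients too. The coefficient of $\theta^j$ in $f(t+t\sigma)$ is $\partial_jf$, and its valuation is therefore at least $v_\pp(f)-2jv_\pp(\beta_1)$. If the different exponent $d_\pp$ is positive, then $v_\pp(\beta_1)\le d_\pp+1\le2d_\pp$, which gives the first claim. At the other places $\xi$ is regular and $d\xi/dt$ is a unit. There the series $\xi(t+\sigma)-\xi(t)$ has an inverse with regular coefficients, which gives the second.
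\end{proof}

\subsection{Norms and degrees}
Let $W$ be a finite dimensional $K$-space. A \emph{norm} on $W$ at a place $\pp$ is a function $\nu_\pp(Q)=\min_iv_\pp(\lambda_i(Q))$, where the $\lambda_i$ are finitely many linear forms that span the dual space. Its lattice is $\{Q:\nu_\pp(Q)\ge0\}$. Suppose a norm is given at every place, and that at all but finitely many places the forms are the coordinates in one fixed basis. This is the same as a vector bundle on the curve. Subspaces and quotients inherit lattices, by intersection and by image, and so they have integer degrees. For a line, $\deg(KQ)=\sum_\pp\nu_\pp(Q)\deg\pp$. The \emph{slope} is the degree divided by the dimension. The following standard facts are used.

\begin{enumerate}[(F1)]
\item $\deg(W/U)=\deg W-\deg U$, the degrees of subspaces are bounded above, and
\[
\deg(U+U')+\deg(U\cap U')\ge\deg U+\deg U' .
\]
\item The degree of a subquotient is a sum of local terms, each nondecreasing in the norm at its place. Adding $1$ to the norm at a rational place adds $1$ to every slope.
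\item Call a linear form $e:W\to K$ \emph{$\tau$-bounded} if $v_\pp(e(Q))\ge\nu_\pp(Q)-\tau\,\Ind(\pp=\infty)$ for all $Q$ and $\pp$. If such an $e$ is nonzero, then $\deg(W/\ker e)\le\tau$.
\item Give $W^{\otimes J}$ the norms defined by the products $\lambda_{i_1}\otimes\cdots\otimes\lambda_{i_J}$. A tensor product of $J$ forms that are $\tau$-bounded is $J\tau$-bounded.
\end{enumerate}
Fact (F3) holds because principal divisors have degree zero. Fact (F4) holds because a form satisfies $v_\pp(e(Q))\ge\nu_\pp(Q)$ for all $Q$ exactly when it is a combination of the $\lambda_i$ with coefficients regular at $\pp$.

\subsection{The decoder}
Fix a metric $P$, and let $\tilde P_a$ be the average of $P_a$ and the uniform distribution. Choose integers $t_a(\omega)$ with $0\le t_a(\omega)+m\ln\tilde P_a(\omega)\le2$. Then
\begin{equation}\label{eq:kraft}
\sum_\omega e^{-t_a(\omega)/m}\le1,\qquad0\le t_a(\omega)\le ms\ln q+3m .
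\end{equation}
Call $\vr f\in\LL_0^s$ a \emph{candidate} if the word $(A_ac_a(\vr f))_a$ is within the radius in (c). Put
\[
\tau=\Big\lceil m\Big(\frac{1-R}2-\epsilon\Big)n\ln p\Big\rceil+3mN+g .
\]
Every candidate satisfies $\sum_at_a(A_ac_a(\vr f))\le\tau-g$. Let $\Lambda=(1-R-6\eta)\,m\ln m$. By \eqref{eq:par}, $\Lambda\ge(\frac{1-R}2-4\eta)\,m\ln q$ and $\eta m\ln q\ge1$. Therefore
\begin{equation}\label{eq:tau}
\tau\le sN(\Lambda-6+o(1)).
\end{equation}

The rows are divided into $s/u$ groups of size $u$, and each group is treated separately. Fix a group. Its rows are called \emph{tag} rows, and all other rows are called \emph{main} rows. Put $r_0=3m\ell d$. Let $r_i=r$ for a tag row and $r_i=r-r_0$ for a main row. By \eqref{eq:par}, $r-r_0\ge(1-R-5\eta)N$.

Introduce variables $Y_{ij}$ for $i\le s$ and $0\le j<m$, standing for $\partial_jf_i$. They are arranged in a column $Y$ of $s$ jets. Let $V$ be the space of polynomials in $Y$ over $K$ of total degree at most $D=\lfloor sm(\ln m+1)\rfloor$. Its dimension is at most $2^{D+sm}=n^{O(1)}$. Norms on $V$ are defined as follows.

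At a place $\pp$ other than $1,\ldots,N$, put
\[
\nu_\pp(Y_{ij})=r_i\,\Ind(\pp=\infty)-jE_\pp .
\]
Extend this additively to monomials $M$, and let $\nu_\pp(\sum\beta_MM)=\min_M(v_\pp(\beta_M)+\nu_\pp(M))$. At a place $a$, write $v_a(Q)$ for the least valuation of a coefficient of $Q$, and put
\begin{equation}\label{eq:norm}
\nu_a(Q)=\min_{c\in\F^s}\Big\{t_a(A_ac)+v_a\big(Q(Y+[c/T_a])\big)\Big\}.
\end{equation}
Component $j$ of $[c/T_a]$ is $\pm cT_a^{-j-1}$. Hence, by \eqref{eq:kraft},
\begin{equation}\label{eq:sand}
|\nu_a(Q)-v_a(Q)|\le mD+\max_\omega t_a(\omega)\le C_1s\qquad(Q\neq 0),
\end{equation}
where the integer $C_1$ depends only on $q$. The remaining parameters can now be fixed:
\begin{equation}\label{eq:const}
C_2=12C_1\ln q,\qquad J=\lceil2m(C_2+1)\rceil,\qquad u=\lceil J/\eta\rceil,\qquad\kappa=\lceil e^{C_2s}\rceil .
\end{equation}

\emph{Step 1.} The decoder computes the $\F$-space of all $\tau$-bounded forms $e$ on $V$. This is a linear system of polynomial size. Indeed, by \eqref{eq:sand} and the conditions at the other places, each value $e(M)$ lies in a Riemann--Roch space of polynomial dimension. At the place $a$, the form $e$ must be a regular combination of the $q^s\dim V$ forms that define \eqref{eq:norm}. By \eqref{eq:sand}, this is a linear condition on $2C_1s$ terms of the local expansion of each $e(M)$.

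Let $V_{\rm tag}\subseteq V$ consist of the polynomials in the $um$ tag variables. The decoder computes the $K$-space
\[
I=\{Q\in V_{\rm tag}:\ e(Q)=0\text{ for every $\tau$-bounded }e\}.
\]
The tag jets of every candidate $\vr f$ are a common zero of $I$. To see this, write $t_a=t_a(A_ac_a(\vr f))$. The difference $[\vr f]-[c_a(\vr f)/T_a]$ is regular at $a$, so $v_a(Q([\vr f]))\ge\nu_a(Q)-t_a$. At the other places Lemma~\ref{lem:pole} gives $v_\pp(Q([\vr f]))\ge\nu_\pp(Q)$. The divisor $\tau\infty-\sum t_aa$ has degree at least $g$, so its Riemann--Roch space contains some $\phi\ne0$. The form $Q\mapsto\phi\,Q([\vr f])$ is then $\tau$-bounded, and so it annihilates $I$.

The heart of the proof is the following statement. It is proven in the next two subsections.

\begin{proposition}\label{prop}
Except with probability $p^{-4n}$ over the matrices $A_a$, the following holds. As $Y_{\rm tag}$ ranges over the common zeros of $I$ in the algebraic closure $\bar K$, the vectors $(Y_{i0})_{i\in\rm tag}\in\bar K^u$ span a space of dimension less than $J$.
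\end{proposition}

\emph{Step 2.} Koll\'ar's effective Nullstellensatz \cite{Kol} states the following. If a linear form $\lambda$ vanishes on the common zeros, over an algebraically closed field, of polynomials $Q_i$ of degree at most $D$ in $um$ variables, where $D\ge3$, then $\lambda^{e}=\sum G_iQ_i$ for some $e\le D^{um}$, with $\deg G_iQ_i\le2D^{um}$.

Let $\hat e$ be the least power of $q$ that is at least $D^{um}$. The decoder finds all $\beta\in K^u$ for which $\sum_{i\in\rm tag}\beta_iY_{i0}^{\hat e}$ is a combination of elements of $I$ with polynomial multipliers of degree at most $3\hat e$. This is linear algebra over $K$ in dimension $(\log n)^{O(1)}$. The $\hat e$-th power of a linear form has exactly this shape, and the dimension of the solution space does not change on passing to $\bar K$. By Proposition~\ref{prop}, this dimension exceeds $u-J$.

Every candidate satisfies the equations $\sum\beta_if_i^{\hat e}=0$. They are $\F$-linear, and they define a $K$-subspace of $K^u$ of dimension less than $J$. Some set of fewer than $J$ coordinates determines a vector in that subspace. Its intersection with $\LL_0^u$ therefore has $\F$-dimension at most $JN$.

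\emph{Step 3.} Combining all groups gives an $\F$-space $\mathcal E\subseteq\LL_0^s$ of dimension at most $k_0$ that contains all candidates. It does not depend on $\Phi$. The probability that $\ker\Phi$ contains $j$ independent vectors of $\mathcal E$ is at most $q^{jk_0}q^{-2jk_0}$. Since $k_0=\Omega(n)$, this is at most $p^{-4n}$ for a constant $j$. The decoder lists the codewords of $\mathcal E\cap\ker\Phi$ if that space has dimension less than $j$, and otherwise stops. The total failure probability is at most $(s/u+1)p^{-4n}\le p^{-3n}$. This proves (c), given Proposition~\ref{prop}.

\subsection{An invariant space of large expected slope}
The objects in this subsection are used only in the analysis. Regard $V^{\otimes J}$ as a space of polynomials in $J$ columns $Y^1,\ldots,Y^J$, with the norms of (F4). Its norm at $a$ is
\[
\nu_a^{A_a}(Q)=\min_{c^1,\ldots,c^J}\Big\{\sum_{i\le J}t_a(A_ac^i)+v_a\big(Q(Y^1+[c^1/T_a],\ldots,Y^J+[c^J/T_a])\big)\Big\}.
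\]
For each $a$ draw $\kappa^2$ independent uniform matrices $A$ from $GL_s(\F)$, and let $\nu_a^+$ be the minimum of the corresponding norms $\nu_a^A$. Both $\nu_a^A$ and $\nu_a^+$ are within $B=JC_1s$ of $v_a$. Let $\deg^+$ be the degree computed with the norms $\nu_a^+$, the norms at the other places being unchanged. Put
\[
\overline{\deg}=\E\deg^+,\qquad\mu=JsN(\Lambda-2).
\]

\begin{lemma}\label{lem:count}
Some subspace $V'\subseteq V^{\otimes J}$ involves only main variables and has $\overline{\deg}\,V'>\mu\dim V'$.
\end{lemma}
\begin{proof}
Give $Y_{ij}$ the weight $j+1$, and let $w(M)$ be the weight of a monomial. Draw a monomial in the main variables of one column with probability $e^{-w(M)/m}/\Psi$, where $\Psi$ is the normalizing sum. The exponents are independent and geometric. The exponent of $Y_{ij}$ has mean $1/(e^{(j+1)/m}-1)$, which lies between $\frac m{j+1}-\frac12$ and $\frac m{j+1}$. The mean degree per row is therefore strictly between $m\ln m$ and $m(\ln m+1)$. By the law of large numbers, the total degree lies in $[(s-u)m\ln m,\,D]$ with probability at least $\frac12$. Such monomials have weight at most $mD$. Hence, for some $w$, the set $\mathcal M$ of those of weight exactly $w$ satisfies
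\begin{equation}\label{eq:M}
|\mathcal M|\ge\Psi e^{w/m}/(2mD+2).
\end{equation}
Let $V'$ be spanned by the products of $J$ monomials from $\mathcal M$, one in each column. Degrees are computed relative to this basis.

The places other than $1,\ldots,N$ contribute to the slope of $V'$ at least
\[
J\big((r-r_0)(s-u)\,m\ln m-mD\deg E\big)\ge JsN(\Lambda-o(1)).
\]
Here $mD\deg E\le\eta sNm\ln m$ follows from \eqref{eq:par}, \eqref{eq:degE} and $D\le2sm\ln m$.

At a place $a$, put $\lambda=\lceil m\ln(\kappa^2m(2mD+2)^J)\rceil$, and consider the lattice of all $Q\in V'$ with $v_a(Q)\ge\lambda$. After translation by $([c^i/T_a])_{i\le J}$, the coefficient of a monomial $M$ in such a $Q$ has valuation at least $\lambda-Jw+w(M)$. For $\nu_a^+(Q)\ge0$ it must be at least $-t$, where $t=\sum_it_a(Ac^i)$. This imposes at most $(Jw-\lambda-t-w(M))_+$ linear conditions over $\F$. Sum over $M$, over the tuples $(c^i)$ and over the $\kappa^2$ matrices $A$. Using $x_+\le me^{x/m}$, \eqref{eq:kraft} and \eqref{eq:M}, the number of conditions is at most
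\[
\kappa^2m\,e^{(Jw-\lambda)/m}\,\Psi^J\le|\mathcal M|^J=\dim V'.
\]
So the place $a$ contributes at least $-\lambda-1$ to the slope, whatever the matrices are. By \eqref{eq:const}, $\lambda+1\le Js+o(s)$. The slope of $V'$ is thus at least $JsN(\Lambda-1-o(1))>\mu$.
\end{proof}

The function $\psi(U)=\overline{\deg}\,U-\mu\dim U$ on subspaces of $V^{\otimes J}$ is supermodular by (F1). It is bounded above and its values form a discrete set, so it has maximizers. By supermodularity, a sum of maximizers is a maximizer. Let $W$ be the largest one. It depends on the metric and on the group of rows, but not on the matrices. By maximality,
\begin{equation}\label{eq:quot}
\overline{\deg}(W/U)\ge\mu\dim(W/U)\qquad\text{for all }U\subseteq W.
\end{equation}
Also $W\cap V'\ne0$, since otherwise $\psi(W+V')\ge\psi(W)+\psi(V')>\psi(W)$.

\begin{lemma}\label{lem:sym}
If the tag jets $Y^1_{\rm tag},\ldots,Y^J_{\rm tag}$ over $\bar K$ are a common zero of $W\cap V_{\rm tag}^{\otimes J}$, then their components of order zero are linearly dependent.
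\end{lemma}
\begin{proof}
Let $\mathcal H$ be the set of functions $\sum_{i<m}\xi^i\phi_i^m$ with $\phi_i\in\LL(2\ell d\,\infty)$. It is contained in $\LL(r_0\infty)$. For an $(s-u)\times u$ matrix $G$ over $\mathcal H$, let $\sigma_G$ be the substitution
\[
Y_{\rm main}\mapsto Y_{\rm main}+[G]\,Y_{\rm tag},
\]
applied to all $J$ columns. By Lemma~\ref{lem:pole} and the choice of the $r_i$, both $\sigma_G$ and its inverse $\sigma_{-G}$ preserve the lattices at all places other than $1,\ldots,N$.

At a place $a$, both substitutions have regular coefficients. Moreover $\sigma_G$ maps $[c/T_a]$ to $[S_ac/T_a]$ plus a regular jet, where $S_a\in GL_s(\F)$ adds $G(a)c_{\rm tag}$ to $c_{\rm main}$. It follows that
\[
\nu_a^A(Q\circ\sigma_G)=\nu_a^{AS_a^{-1}}(Q).
\]
Since $AS_a^{-1}$ is again uniform, $\sigma_G$ preserves $\overline{\deg}$. It therefore preserves $W$.

Take a nonzero $Q\in W\cap V'$. Let $Z$ be an $(s-u)\times u$ matrix of jets with indeterminate components. Consider $Q((Y^i_{\rm main}+ZY^i_{\rm tag})_{i\le J})$ as a polynomial in $Z$, of degree at most $JD$, with coefficients in $V^{\otimes J}$. Its value at every $Z=[G]$ lies in $W$. Because $m$ is a power of $p$,
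\[
\Big[\sum_i\xi^i\phi_i^m\Big]=\sum_i\phi_i^m\,[\xi^i],
\]
and the jets $[\xi^i]=(\xi+\theta)^i$ for $i<m$ form a basis over $K$. In this basis the matrices $[G]$ form a grid whose side is at least $q^{\ell d}>JD$. By interpolation, all coefficients of the polynomial lie in $W$.

Let $Q_{\rm top}\neq 0$ be the homogeneous part of $Q$ of highest degree. The part of the polynomial that has this degree in $Z$ is $Q_{\rm top}(ZY^1_{\rm tag},\ldots,ZY^J_{\rm tag})$. Its coefficients thus lie in $W\cap V_{\rm tag}^{\otimes J}$, and at a common zero it vanishes for all $Z$ over $\bar K$. Suppose the components of order zero were independent. The $u\times J$ matrix $(Y^1_{\rm tag},\ldots,Y^J_{\rm tag})$ would then have a left inverse over $\bar K[\theta]/(\theta^m)$. The arguments $ZY^i_{\rm tag}$ would take all possible values, which contradicts $Q_{\rm top}\ne0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop}}
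Two general lemmas are needed to pass from \eqref{eq:quot} to the actual matrices $A_a$.

\begin{lemma}\label{lem:stab}
Let $\varphi=\varphi_0+\varphi_1+\cdots+\varphi_N$ be a sum of integer functions on the subspaces of a vector space of dimension $\Delta$, each vanishing at the zero subspace. Suppose that $\varphi_0$ is fixed, and that $\varphi_1,\ldots,\varphi_N$ are independent, each with finitely many outcomes. Suppose that in every outcome $\varphi$ is submodular and bounded below, and that
\[
|\varphi_a(U')-\varphi_a(U)|\le B(\dim U'-\dim U)\qquad(U\subseteq U',\ a\ge1).
\]
If $\E\varphi(U)\ge\mu\dim U$ for all $U$, then
\[
\E\min_{U\ne0}\frac{\varphi(U)}{\dim U}\ge\mu-3B\sqrt{N\ln\Delta}.
\]
\end{lemma}
\begin{proof}
The case $\Delta=1$ is trivial. A \emph{weighted flag} $x$ is a family of subspaces $U_t=\mathrm{span}\{e_i:x_i>t\}$, $t\ge0$, where $(e_i)$ is a basis and $(x_i)$ is a probability vector. Let $H(x)$ be the entropy of $(x_i)$ in nats. Extend each function on subspaces to weighted flags by $\varphi(x)=\int_0^\infty\varphi(U_t)\,dt$. For a fixed basis this is the Lov\'asz extension, so $\varphi$ is convex in $(x_i)$ \cite{Lov}. Each $\varphi_a$ with $a\ge1$ is $B$-Lipschitz in the $\ell_1$ norm.

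For $\gamma>0$, let $x$ minimize $\varphi-\gamma H$ over all weighted flags, with ties broken by a fixed rule. A minimizer exists, because the integer vectors of values of $\varphi$ on complete flags are bounded below and so have finitely many minimal elements. Let $x'$ be the minimizer after $\varphi_a$ is replaced by an independent copy $\varphi_a'$.

Any two flags admit a common basis, so $x$ and $x'$ lie in one simplex. On this simplex both objectives are $\gamma$-strongly convex in $\ell_1$, by Pinsker's inequality. Adding the two optimality inequalities gives
\[
\gamma\|x-x'\|_1^2\le(\varphi_a-\varphi_a')(x')-(\varphi_a-\varphi_a')(x)\le2B\|x-x'\|_1 .
\]
Hence $\varphi_a(x)\ge\varphi_a(x')-2B^2/\gamma$. Write $\bar\varphi_a$ for the mean of the random function $\varphi_a$. The flag $x'$ is independent of $\varphi_a$ and has the same law as $x$, so $\E\varphi_a(x')=\E\bar\varphi_a(x)$. Summing over $a$ and using $\int\dim U_t\,dt=1$ gives
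\[
\E\varphi(x)\ge\mu-2NB^2/\gamma .
\]
Comparing $x$ with uniform weights on a basis of $U$ gives $\varphi(U)/\dim U\ge\varphi(x)-\gamma\ln\Delta$. Now take $\gamma=B\sqrt{2N/\ln\Delta}$.
\end{proof}

The second lemma is a form of rejection sampling (compare \cite{HJMR}).

\begin{lemma}\label{lem:coup}
Let $A_1,\ldots,A_N$ be independent with finite ranges, and let $\mathcal B$ be an event of probability $\pi>0$. For each $a$ independently, let $\mathcal S_a$ consist of $\kappa^2$ independent copies of $A_a$, where $\kappa\ge2$. The $\mathcal S_a$ can be coupled with a vector $A^*$, distributed as $(A_a)$ conditioned on $\mathcal B$, so that
\[
\E\,\big|\{a:A_a^*\notin\mathcal S_a\}\big|\le\frac{\ln(1/\pi)+2N}{\ln\kappa}.
\]
\end{lemma}
\begin{proof}
Generate the coordinates in order. Let $\varrho$ be the conditional density of $A_a^*$ given the earlier coordinates, relative to the law of $A_a$. Let $\delta_a$ be the corresponding divergence, and let $\zeta$ be the conditional probability that $\varrho(A_a^*)\le\kappa$. Draw a fresh infinite sequence of copies of $A_a$, whose first $\kappa^2$ terms form $\mathcal S_a$. Accept each term with probability $(\varrho/\kappa)\Ind(\varrho\le\kappa)$. With probability $\zeta$, let $A_a^*$ be the first accepted term. Otherwise draw it from its conditional law on $\{\varrho>\kappa\}$.

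This gives the required laws. The conditional probability that $A_a^*\notin\mathcal S_a$ is at most
\[
(1-\zeta)+\zeta(1-\zeta/\kappa)^{\kappa^2}\le(1-\zeta)+1/\kappa .
\]
Since $-\varrho\ln\varrho\le1$, the conditional mean of $(\ln\varrho(A_a^*))_+$ is at most $\delta_a+1$. Markov's inequality gives $1-\zeta\le(\delta_a+1)/\ln\kappa$. Finally, $\sum_a\E\delta_a=\ln(1/\pi)$ by the chain rule.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Apply Lemma~\ref{lem:stab} to the dual of $W$, with $\varphi(U)=\deg^+(W/U^\perp)$. Here $\varphi_0$ is the degree computed with $v_a$ at the places $a$, and $\varphi_a$ is the change caused by replacing $v_a$ with $\nu_a^+$. The hypotheses follow from (F1), (F2) and \eqref{eq:quot}. Let $\mu^+$ be the least slope of a nonzero quotient of $W$ under $\deg^+$. Since $B$ and $\ln\dim W$ are $O(s)$, and $s=o(N)$,
\begin{equation}\label{eq:low}
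\E\mu^+\ge\mu-o(sN)=JsN(\Lambda-2-o(1)).
\end{equation}

Let $\mathcal B$ be the event that, under the actual norms $\nu_a^{A_a}$, some nonzero quotient of $W$ has slope at most $J\tau$. Suppose its probability is $\pi\ge p^{-4n}$. Then $\ln(1/\pi)+2N\le6sN\ln q$. In the coupling of Lemma~\ref{lem:coup}, the expected number of places with $A_a^*\notin\mathcal S_a$ is therefore at most $6N\ln q/C_2$. At those places $\nu_a^+\le\nu_a^{A_a^*}+2B$, and at the others $\nu_a^+\le\nu_a^{A_a^*}$. By (F2), \eqref{eq:const} and \eqref{eq:tau},
\[
\E\mu^+\le J\tau+2B\cdot\frac{6N\ln q}{C_2}=J\tau+JsN\le JsN(\Lambda-5+o(1)).
\]
This contradicts \eqref{eq:low}. Hence $\mathcal B$ has probability less than $p^{-4n}$.

Assume that $\mathcal B$ does not occur. By (F3) and (F4), every tensor product of $J$ forms on $V$ that are $\tau$-bounded vanishes on $W$. Let $Y^1_{\rm tag},\ldots,Y^J_{\rm tag}$ be common zeros of $I$ over $\bar K$. Evaluation at each of them annihilates $I$. By the definition of $I$, it is a $\bar K$-combination of restrictions to $V_{\rm tag}$ of $\tau$-bounded forms. Evaluation at the whole tuple therefore annihilates $W\cap V_{\rm tag}^{\otimes J}$. By Lemma~\ref{lem:sym}, the components of order zero of any $J$ common zeros of $I$ are linearly dependent. This proves the proposition, and with it Theorem~\ref{th:list}.
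\end{proof}

\end{document}
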